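\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Vanishing SAF and nonorientable surfaces]{Every pseudo-Anosov
  stretch factor with vanishing SAF invariant occurs on a
  nonorientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that pseudo-Anosov maps with vanishing SAF invariant and
  pseudo-Anosov maps of nonorientable surfaces have exactly the same
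  stretch factors. We also determine, up to cyclotomic factors, all
  homological characteristic polynomials of pseudo-Anosov maps of
  nonorientable surfaces with an orientable foliation.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that an interval exchange transformation translates intervals
of lengths $l_1,\ldots,l_n$ by $t_1,\ldots,t_n$. Its
\emph{Sah--Arnoux--Fathi (SAF) invariant} is
$\sum l_i\wedge t_i\in\RR\wedge_\QQ\RR$. Consider an
orientation-preserving pseudo-Anosov map of a closed orientable
surface whose foliations are transversely orientable. It has
\emph{vanishing SAF invariant} if this sum is zero for the first
return maps of its foliations. This happens if and only if its stretch
factor $\lambda$ is not a Galois conjugate of $1/\lambda$
\cite[Lemma 2]{CS13}, \cite[Theorem 1]{DS16}.

A map of the kind just considered is a \emph{nonorientable lift} if it
is obtained by lifting a pseudo-Anosov map of a nonorientable surface
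to the oriented double cover. Strenner \cite[Theorem 1.1]{Str18}
proved that nonorientable lifts have vanishing SAF invariant. He
showed that the converse fails for individual maps, and asked whether
the vanishing always comes from a symmetry. We prove the converse for
stretch factors, and we identify the numbers that occur.

\begin{theorem}\label{thm:converse}
  For a real number $\lambda>1$, the following are equivalent.
  \begin{enumerate}
  \item $\lambda$ is the stretch factor of a pseudo-Anosov map with
    vanishing SAF invariant.
  \item $\lambda$ is the stretch factor of a nonorientable lift.
  \item $\lambda$ is the stretch factor of a pseudo-Anosov map of a
    closed nonorientable surface, with no assumption on the
    foliations.
  \item $\lambda$ is an algebraic unit, and each of its other Galois
    conjugates $\mu$ satisfies $1/\lambda<|\mu|<\lambda$.
  \end{enumerate}
\end{theorem}

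For example, every Pisot unit of degree at least three is the stretch
factor of a nonorientable lift. The new implication is that (4)
implies the other statements. It solves the nonorientable version of
Fried's realization problem for bi-Perron units \cite{Fri85}, without
passing to a power of $\lambda$. On orientable surfaces, suitable
powers have been realized for Salem numbers by Pankau \cite{Pan20},
for bi-Perron units whose conjugates are real or unimodular by Liechti
and Pankau \cite{LP20}, and for Mahler measures of irreducible
hyperbolic toral automorphisms by Kenyon \cite{Ken19}. Kenyon needs no
power for cubic Pisot units of norm one.

Theorem~\ref{thm:converse} follows from a result about the whole
action on cohomology. Let $\psi$ be a pseudo-Anosov map of a closed
nonorientable surface $N$, and suppose that one of its foliations is
transversely orientable, hence defined by a closed 1-form $\omega$.
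After replacing $\psi$ by $\psi^{-1}$ if necessary, we have
$\psi^*\omega=\eps\lambda\omega$ with $\eps=\pm1$. We then say that
$\psi$ has \emph{sign} $\eps$, and we write $p_\psi$ for the
characteristic polynomial of $\eps\psi^*$ on $H^1(N,\RR)$. Strenner's
certificate that a map is not a lift \cite[Theorem 1.3]{Str18} rests
on the facts that $p_\psi(0)=\pm1$ and that $p_\psi$ is reciprocal
mod~2. There turns out to be one more family of obstructions.

For a monic $p\in\ZZ[x]$ with $p(0)=\pm1$ and roots $\mu_i$, put
\[
  P(x)=\prod_i(1-\mu_ix),\qquad P^\vee(x)=\prod_i(1-x/\mu_i),
\]
and define rational numbers $o_k$ by
\begin{equation}\label{eq:ok}
  \frac{P^\vee(x)}{P(x)}=\prod_{k\ge1}
  \left(\frac{1+x^k}{1-x^k}\right)^{o_k}.
\end{equation}
We call such a polynomial $p$ \emph{admissible} if
\begin{itemize}
\item it has a simple root $\lambda>1$, and its other roots satisfy
  $1/\lambda<|\mu|<\lambda$,
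\item and every $o_k$ is a nonnegative integer.
\end{itemize}
The $o_k$ are integers exactly when $p$ is reciprocal mod~2
(Lemma~\ref{lem:exponents}). Their nonnegativity is the additional
obstruction. By a \emph{cyclotomic product} we mean a product of
cyclotomic polynomials, up to sign. Cyclotomic factors have no effect
on admissibility.

\begin{theorem}\label{thm:polynomials}
  Let $p\in\ZZ[x]$ be monic without cyclotomic factors, and let
  $\eps=\pm1$. There is a pseudo-Anosov map $\psi$ of sign $\eps$ on a
  closed nonorientable surface such that $p_\psi/p$ is a cyclotomic
  product if and only if $p$ is admissible.
\end{theorem}

The cyclotomic factor cannot be omitted, or even bounded in terms of
the degree of $p$.

\begin{proposition}\label{prop:genus}
  For large integers $a$, the polynomial $p=x^5-4ax^4-10a^2x^2-1$ is
  admissible. If $p_\psi/p$ is a cyclotomic product, then
  $\deg p_\psi>a^2$.
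\end{proposition}

Our surfaces have very large genus, and we leave the following open.

\begin{question}
  Suppose $\lambda$ has degree $d$ and satisfies the conditions of
  Theorem~\ref{thm:converse}. Is some power of $\lambda$ the stretch
  factor of a nonorientable lift in genus $d$?
\end{question}

\subsection{Some remarks}

The number $o_k$ counts periodic orbits along which $\psi$ reverses
the local orientation. We show this with the Lefschetz formula, which
was used to restrict characteristic polynomials by Lanneau and
Thiffeault \cite{LT11} and, for orientation-reversing maps, by
Dehornoy, Lanneau, Liechti and Perroud \cite{DLLP26}.

The construction in Section~\ref{sec:geometry} joins two cyclically
symmetric systems of annuli along slits. One system is of the type in
Penner's construction \cite{Pen88}. It extends the examples of Liechti
and Strenner \cite{LS20}, who compose a Dehn twist with a rotation.
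The other is modeled on Thurston's construction with twists of equal
sign \cite{Thu88}.

Theorem~\ref{thm:polynomials} is analogous to the Spectral Conjecture
of Boyle and Handelman \cite{BH91}, proved over $\ZZ$ by Kim, Ormes
and Roush \cite{KOR00}. In Section~\ref{sec:algebra} we borrow two
ideas from \cite{KOR00}: dividing out the short periodic orbits (see
also \cite[Section 5]{BBG06}), and working with polynomial matrices.

\section{Proof of the converse}

In this section we deduce Theorem~\ref{thm:converse} from
Theorem~\ref{thm:polynomials}.

\begin{lemma}[{\cite[Theorem 5.3]{McM03}}]\label{lem:mcmullen}
  Consider an orientation-preserving pseudo-Anosov map of a closed
  orientable surface $S$, with transversely orientable foliations and
  stretch factor $\lambda$. For some sign $\eps$, the numbers
  $\eps\lambda$ and $\eps/\lambda$ are simple eigenvalues on
  $H^1(S,\RR)$. All other eigenvalues satisfy
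  $1/\lambda<|\mu|<\lambda$.
\end{lemma}

Every $Z\in1+x\ZZ[[x]]$ has a unique product expansion as in
\eqref{eq:ok}. We call the $o_k$ its \emph{exponents}. If
$\log Z=\sum s_kx^k/k$, they are determined by
\begin{equation}\label{eq:sk}
  s_k=\sum_{j\mid k,\ k/j\text{ odd}}2j\,o_j.
\end{equation}
For $Z=P^\vee/P$ we have $s_k=\sum_i(\mu_i^k-\mu_i^{-k})$.

\begin{lemma}\label{lem:exponents}
  The exponents of $Z$ are all integers if and only if $Z\equiv1$
  mod~2. If $\sqrt\lambda\le\kappa<\lambda$ and
  $\log((1-\lambda x)Z)$ is holomorphic and bounded on
  $|x|<1/\kappa$, then $2o_k=\lambda^k/k+O(\kappa^k)$. The implied
  constant depends only on $\lambda$, $\kappa$ and the bound.
\end{lemma}
\begin{proof}
  We have $(1+x^k)/(1-x^k)=1+2x^k+\cdots\equiv1$ mod~2. The first
  claim follows by removing one factor at a time. For the second,
  Cauchy's estimate gives $s_k=\lambda^k+O(k\kappa^k)$, and M\"obius
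  inversion of \eqref{eq:sk} gives
  $|2ko_k-s_k|\le\sum_{j\le k/3}|s_j|$.
\end{proof}

\begin{lemma}\label{lem:multiple}
  If $\lambda$ satisfies condition (4) of Theorem~\ref{thm:converse},
  then it is the largest root of an admissible polynomial.
\end{lemma}
\begin{proof}
  Let $p$ be the minimal polynomial of $\lambda$, of degree $d$.
  Choose $\kappa\in(\sqrt\lambda,\lambda)$ so that the other roots
  satisfy $1/\kappa<|\mu|<\kappa$. Every series in $1+x\ZZ[[x]]$ is
  congruent mod~2 to a product of distinct factors $1+x^k$. Hence
  there are $U,V\in1+x\ZZ[[x]]$, holomorphic and zero-free in the unit
  disk, with $PU\equiv P^\vee V\equiv1$ mod~2. By
  Lemma~\ref{lem:exponents}, the exponents of $P^\vee V/(PU)$ are
  integers, and only finitely many are negative. Multiplying $U$ by
  finitely many factors $(1-x^k)/(1+x^k)$, we make them all
  nonnegative.

  There are infinitely many $\ell$ such that $P$ divides
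  $1+x^{\ell+d}$ mod~2. For these, put
  \[
    E_\ell=\sum_{k\le\ell/2}U_kx^k+\sum_{k<\ell/2}V_kx^{\ell-k},
    \qquad E_\ell^\vee=x^\ell E_\ell(1/x).
  \]
  Comparing coefficients from both ends shows that
  $E_\ell\equiv(1+x^{\ell+d})/P$ mod~2. So $pE_\ell^\vee$ is monic,
  has constant coefficient $\pm1$, and is reciprocal mod~2. Its series
  \eqref{eq:ok} is $P^\vee E_\ell^\vee/(PE_\ell)$.

  As $\ell\to\infty$, we have $E_\ell\to U$ and $E_\ell^\vee\to V$
  locally uniformly in the unit disk. For large $\ell$, the roots of
  $E_\ell^\vee$ therefore lie in $1/\kappa<|x|<\kappa$. Moreover,
  Lemma~\ref{lem:exponents} shows that $o_k>0$ for all $k$ beyond a
  bound independent of $\ell$. The remaining $o_k$ eventually agree
  with those of $P^\vee V/(PU)$. Thus $pE_\ell^\vee$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
  Strenner's theorem is (2)$\Rightarrow$(1). Lemma~\ref{lem:mcmullen}
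  and the criterion of \cite{CS13,DS16} give (1)$\Rightarrow$(4).
  Lemma~\ref{lem:multiple} and Theorem~\ref{thm:polynomials} give
  (4)$\Rightarrow$(3).

  Assume (3). The linear holonomy group of the invariant flat
  structure consists of matrices $\operatorname{diag}(\pm1,\pm1)$ and
  contains a reflection. If it has order four, lift the map to the
  branched double cover whose holonomy is generated by
  $\operatorname{diag}(1,-1)$. In either case we obtain a
  nonorientable surface whose oriented double cover has trivial linear
  holonomy. This gives (2).
\end{proof}

\section{The certificate}

\begin{proposition}\label{prop:necessary}
  Let $\psi$ be a pseudo-Anosov map of sign $\eps$ on a closed
  nonorientable surface $N$. Then $p_\psi$ is admissible. Moreover,
  $o_k$ is the number of periodic orbits of least period $k$ at whose
  points $\psi^k$ reverses the local orientation.
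\end{proposition}
\begin{proof}
  Let $S$ be the oriented double cover, $h$ its deck transformation,
  and $\tilde\psi$ the orientation-preserving lift. As in
  \cite{Str18}, split $H^1(S,\RR)$ into the eigenspaces
  $W^+=H^1(N,\RR)$ and $W^-$ of $h^*$. Since $h$ reverses orientation,
  both are isotropic for the cup product, so they are dual to each
  other. If the $\mu_i$ are the roots of $p_\psi$, then $\tilde\psi^*$
  has eigenvalues $\eps\mu_i$ on $W^+$ and $\eps/\mu_i$ on $W^-$.
  Lemma~\ref{lem:mcmullen} now gives the condition on the roots.
  Clearly $p_\psi(0)=\pm1$.

  The Lefschetz number of $h\tilde\psi^k$ is $-\eps^ks_k$. In
  translation charts in which $\omega$ is the differential of the
  first coordinate, this map has derivative
  $\operatorname{diag}(\eps^k\lambda^k,-\eps^k\lambda^{-k})$. At a
  fixed point, singular or not, it reverses the circle of directions,
  so it fixes exactly two rays. Both are expanded if $\eps^k=1$, and
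  both are contracted if $\eps^k=-1$. The germ can therefore be
  deformed, without creating fixed points, to the germ at a regular
  fixed point, and the index is $-\eps^k$.

  Hence $h\tilde\psi^k$ has exactly $s_k$ fixed points. They lie in
  pairs over the fixed points at which $\psi^k$ reverses the local
  orientation. A point of least period $j$ is of this kind if and only
  if $k/j$ is an odd integer and $\psi^j$ reverses the local
  orientation there. Now compare with \eqref{eq:sk}.
\end{proof}

Nonnegativity does not follow from the other conditions. The
polynomial $x^3(x-5)(x+4)+3x-1$ is reciprocal mod~2. It has a real
root larger than $9/2$, and by Rouch\'e's theorem its other four roots
lie in $2/9<|x|<9/2$. However, $o_1=-1$.

\begin{proof}[Proof of Proposition~\ref{prop:genus}]
  The polynomial $p$ is reciprocal mod~2. As $a\to\infty$, its roots
  are asymptotic to $4a$, $\pm i\sqrt{5a/2}$ and
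  $\pm i/(\sqrt{10}\,a)$. For large $a$ this gives the condition on
  the roots, as well as
  $|s_k-\lambda^k|\le2(0.8\lambda)^k+7(0.1\lambda)^k$. Since $s_1=4a$,
  $s_2=36a^2$ and $s_3=64a^3+30a^2$, we get
  $\lambda^k/6\le s_k\le10\lambda^k$ for all $k$. Hence
  $2ko_k\ge s_k-\sum_{j\le k/3}s_j>0$.

  Let $g=\deg p_\psi$ be the genus of $S$. Regular fixed points of
  $\tilde\psi^2$ have index $-1$. There are at most $2g-2$ singular
  ones, each of index at most 1. So
  $2-\sum(\mu_i^2+\mu_i^{-2})\le2g-2$. The roots of $p$ contribute
  $-4a^2$ to the sum, and the roots of unity contribute at most
  $2(g-5)$. Thus $g>a^2$.
\end{proof}

\section{A geometric construction}\label{sec:geometry}

\begin{proposition}\label{prop:geometry}
  Let $D\ge12$ be a multiple of 6, and put $m=D/3$. Let
  $A=\sum_{0<k<D}A_kx^k$ and $B=\sum_{0<k<2D}B_kx^k$, where the
  coefficients are nonnegative integral $n\times n$ matrices with
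  $A_{D-k}=A_k^T$ and $B_{2D-k}=B_k^T$. Put
  \[
    M(x)=I-\frac{A(x)}{1+x^D}-\frac{B(x)}{1-x^{2D}}.
  \]
  Suppose that all entries of $A_m,A_{m+1},B_m,B_{m+1}$ are at least
  $30nD$. Suppose also that $\det M$ has a zero in $(0,1)$, and that
  the smallest one, $1/\lambda$, satisfies $\lambda^m\ge10$.

  Then for each $\eps=\pm1$ there is a pseudo-Anosov map $\psi$ of a
  closed connected surface $X$, with a foliation defined by a closed
  1-form $\omega$, such that $\psi^*\omega=\eps\lambda\omega$ and
  \[
    \det\big(I-\eps x\psi_*\mid H_1(X,\RR)\big)=C(x)\det M(x)
  \]
  for a cyclotomic product $C$.
\end{proposition}

The proof takes up this section. We build flat surfaces $X_s$,
$s\in\ZZ$, out of parallelograms, and think of $s$ as time. Each $X_s$
is an affine image of $X_{s-1}$. Recutting some annuli shows that it
is also isometric to $X_{s-1}$.

\subsection{The vectors}

For $0<x<1$ the matrix $I-M(x)$ is positive. Its spectral radius is an
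eigenvalue, is continuous in $x$, and tends to 0 with $x$. So it
equals 1 at $x=1/\lambda$. Let $(a_i)$ and $(b_i)$ be positive right
and left eigenvectors there. For $t\in\ZZ$ put
\[
  z_{i,t}=\frac{(a_i\lambda^t,\ b_i\lambda^{-t-D})}{1+\lambda^{-D}},
  \qquad
  w_{i,t}=\frac{(a_i\lambda^t,\ -b_i\lambda^{-t-2D})}{1-\lambda^{-2D}}.
\]
A bar denotes reflection in the horizontal axis, so $z_{i,t}$ and
$\bar w_{i,t}$ lie in the open first quadrant. We have
\begin{gather}
  w_{i,t}-w_{i,t-D}=z_{i,t},\label{eq:wz}\\
  w_{i,0}-w_{i,-2D}=(a_i,b_i)
  =\sum_{j,k}(A_k)_{ij}\,z_{j,-k}+\sum_{j,k}(B_k)_{ij}\,\bar w_{j,-k},
  \label{eq:hol}\\
  \det(z_{i,t},z_{j,t-k})>0\quad\text{whenever }(A_k)_{ij}>0.
  \label{eq:area}
\end{gather}
The two coordinates of the last equality in \eqref{eq:hol} are the two
eigenvector equations. For the second coordinate one uses the symmetry
of $A$ and $B$. To see \eqref{eq:area}, note that
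$(1+\lambda^{-D})a_i\ge\lambda^{-k}a_j+\lambda^{-m}a_i$. This gives
$a_i>\lambda^{-k}a_j$, and similarly $b_j>\lambda^{-k}b_i$.

\subsection{The rings}

A \emph{ring} is an annulus formed by a cyclic chain of squares. The
edges between consecutive squares are its \emph{rungs}. Each square
has two directed axes, the \emph{core axis} and the \emph{rung axis},
which are coherent along the ring. We construct two closed surfaces
$Y_A$ and $Y_B$, possibly disconnected, in which every square lies in
two rings.

\emph{The surface $Y_B$.} Take $(B_k)_{ij}$ labels of \emph{kind}
$(i,j,k)$. Choose an involution $\nu$ of the labels that takes kind
$(i,j,k)$ to kind $(j,i,2D-k)$. For each $i$, cyclically order the
labels of the kinds $(i,*,*)$. For $t\in\ZZ/2D$, form a ring
$R'_{i,t}$ with one square $(e,t)$ for each such label $e$. Use the
chosen order if $\eps^t=1$, and its reverse otherwise. For $e$ of kind
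$(i,j,k)$, identify $(e,t)$ with $(\nu e,t-k)$ by the reflection that
exchanges the two directed axes.

The result is $Y_B$. It is connected because $B_m$ and $B_{m+1}$ are
positive. Let $\sigma$ be the symmetry of $Y_B$ that sends $(e,t)$ to
$(e,t+1)$ and multiplies both axes by $\eps$.

\emph{The surface $Y_A$.} Take $(A_k)_{ij}$ new labels of kind
$(i,j,k)$. Choose a permutation $\nu$ taking kind $(i,j,k)$ to kind
$(j,i,D-k)$, such that $\nu^4=1$ and $\nu^2$ fixes at most three
labels of each kind. Divide the labels of the kinds $(i,*,*)$ into at
most $3nD$ \emph{classes of index $i$} with the following properties.
\begin{itemize}
\item Each class is $\nu^2$-invariant and contains at most one label
  fixed by $\nu^2$.
\item Each class contains six entire $\nu$-orbits of size four, with
  representatives $e_{pq}$ for $p=1,2,3$ and $q=1,2$. Here $e_{2q}$
  has kind $(i,i,m)$, while $e_{1q}$ and $e_{3q}$ have kind
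  $(i,i,m+1)$.
\end{itemize}
The lower bound on $A_m$ and $A_{m+1}$ provides enough orbits. Give
each class a cyclic order that is reversed by $\nu^2$ and in which the
five lists
\[
  (e_{p1},e_{p2})\quad(p=1,2,3),\qquad
  (\nu e_{1q},\nu e_{2q},\nu e_{3q})\quad(q=1,2)
\]
appear consecutively. To get such an order, write down one label from
each two-element orbit of $\nu^2$, starting with these lists. Follow
with the fixed label, if there is one, and then with the
$\nu^2$-images in reverse order.

For each class $c$ and $t\in\ZZ/2D$, form a ring $R_{c,t}$ from
squares $(e,t)$, $e\in c$, in this order. For $e$ of kind $(i,j,k)$,
identify $(e,t)$ with $(\nu e,t+D-k)$ by a quarter turn: the rung axis
of the first square is the core axis of the second, and the core axis
of the first is the negative rung axis of the second. Doing this twice
identifies $(e,t)$ with $(\nu^2e,t+D)$ by a half turn. Since $\nu^2$
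reverses the cyclic order, $R_{c,t+D}$ is the ring $R_{c,t}$ with both
axes reversed. We obtain a closed oriented surface $Y_A$.

Let $\sigma_0(e,t)=(e,t+1)$. On $Y_A$, put $\sigma=\sigma_0$ if
$\eps=1$ and $\sigma=\sigma_0^{D+1}$ if $\eps=-1$. On
$Y=Y_A\sqcup Y_B$, the map $\sigma$ then has order $2D$. It takes each
ring with subscript $t$ to the corresponding ring with subscript
$t+1$, multiplying both axes by $\eps$.

The six squares $(e_{1q},1)$, $(e_{2q},0)$, $(e_{3q},1)$ of a class
$c$ form a grid $\Pi_c$ with three rows and two columns. We call it a
\emph{patch}. Its middle row lies in $R_{c,0}$, its outer rows lie in
$R_{c,1}$, and its columns lie in $R_{c,D-m}$. It has two interior
vertices, $O$ between rows 1 and 2, and $O'$ between rows 2 and 3.
Since $D+1$ is prime to $2D$, no two of the patches $\sigma^t\Pi_c$
have a square in common.

\emph{The flat structures.} At time $s$, give the rungs of $R_{c,t}$
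the vector $z_{i,t}$, where $i$ is the index of $c$ and $s-D<t\le s$.
This turns every square of $Y_A$ into a parallelogram. In one of its
descriptions as $(e,t)$, the square has rung side $z_{i,t}$ and core
side $z_{j,t-k}$. By \eqref{eq:area} the parallelograms are coherently
oriented, so $Y_A$ becomes a translation surface.

Similarly, draw $R'_{i,t}$ in the plane with rungs $w_{i,t}$, where
$s-2D<t\le s$. As the core side of a square use $\bar w$, where $w$ is
the rung vector of the other ring through that square. The two
drawings of a square differ by the reflection in the horizontal axis.
Rungs lie in the fourth quadrant and core sides in the first, so
consecutive parallelograms lie on opposite sides of their common rung.

Call the resulting flat surface $Y_s$. The map $\sigma:Y_s\to Y_{s+1}$
is affine. In the charts of the rings, its derivative is
$\eps\operatorname{diag}(\lambda,1/\lambda)$.

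\subsection{The slits}

Let $c$ be a class of index $i$. At time $s$, the \emph{slit} of
$\Pi_c$ is the segment that starts at $O$ and has vector $w_{i,t}$,
where $t$ is the largest multiple of $2D$ with $t\le s$.

\begin{lemma}\label{lem:fit}
  The slit lies in the interior of $\Pi_c$. At times $D-1$ and $D$, it
  does not cross the middle row from one side to the other.
\end{lemma}
\begin{proof}
  Drop the index $i$. We may assume that $0\le s<2D$. The columns have
  rung vector $\pm z_k$, where $k=-m$, $D-m$ or $2D-m$ according as
  $s$ lies in $[0,D-m)$, $[D-m,2D-m)$ or $[2D-m,2D)$. The vector
  $O'-O$ is $z_0$ in the first case and $-z_D$ in the third. By
  \eqref{eq:wz}, the slit ends at $O'+w_{-D}$, $O+w_0$ or $O'+w_D$,
  respectively. In each case the displacement is $w=w_{k+m-D}$.

  Each row has rung vector $\pm z_l$ with $|l-k|\ge m$. Up to a common
  positive factor, for any integer $l$ we have
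  \begin{align*}
    |\det(z_l,z_k)|&=\lambda^{|l-k|}-\lambda^{-|l-k|},\\
    |\det(w,z_l)|&=
    \frac{\lambda^{k-l+m-D}+\lambda^{l-k-m}}{1-\lambda^{-D}}
    \le\frac{2\lambda^{|l-k|-m}}{1-\lambda^{-D}}.
  \end{align*}
  So in the basis $(z_k,z_l)$ of any square of the patch, both
  coordinates of $w$ have absolute value at most
  $2\lambda^{-m}/((1-\lambda^{-D})(1-\lambda^{-2m}))<1/4$.

  This settles the second case, which includes the times $D-1$ and
  $D$. In the other cases, either the slit stays in the middle row, or
  it leaves that row between the points $O'\pm z_k/4$ and ends in the
  third row. Since the rows are convex, the lemma follows.
\end{proof}

For each class $c$ of index $i$, choose a rung of $R'_{i,0}$ as the
\emph{partner} of the slit, with different rungs for different
classes. The slit and its partner have the same vector. Applying
$\sigma^t:Y_{s-t}\to Y_s$ gives a slit in every patch $\sigma^t\Pi_c$,
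with a partner in $R'_{i,t}$.

Cut $Y_s$ along all slits and partners. Glue each side of a slit to
the opposite side of its partner by a translation. This gives a closed
flat surface $X_s$. It is connected, because $Y_B$ is connected and
every component of $Y_A$ contains slits and is not separated by them.
The transition maps have the form
$(\xi,\eta)\mapsto(\xi,\pm\eta)+\text{const}$, so $\omega=d\xi$ is
well defined. The symmetry induces affine maps
$\sigma:X_s\to X_{s+1}$ with $\sigma^*\omega=\eps\lambda\omega$.

\subsection{The isometry}

We now compare the times $-1$ and $0$. Call the rings $R_{c,0}$ and
$R'_{i,0}$ and the slits of the patches $\Pi_c$ \emph{active}. The
surfaces $Y_{-1}$ and $Y_0$ agree outside the active rings, and no two
active rings share a square. At both times, a square $(e,0)$ of kind
$(i,j,k)$ has core side $z_{j,-k}$ in $Y_A$ and $\bar w_{j,-k}$ in
$Y_B$.

Put $u=z_{i,-m}$ and $d=w_{i,-D}$. By \eqref{eq:wz}, an active slit of
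index $i$ ends at $O'+d$ at both times. This point is in the third row
of the patch, since $\det(d,u)>0$. Enlarge $R_{c,0}$ by the triangle
with vertices $O'-u$, $O'+d$, $O'+u$. The slit now lies in the
enlarged ring and joins its two boundary circles. The new boundary
edges $u+d$ and $u-d$ lie in the open first quadrant, because
$\lambda^m\ge10$.

For $s=-1,0$, let $X'_s$ be obtained from $Y_s$ by regluing only the
active slits and their partners. Each enlarged ring of index $i$ is
cut open and inserted into $R'_{i,0}$. Together they form a flat
annulus $Z_{i,s}$ without singular points in its interior. We call the
arcs along which its pieces are glued \emph{seams}.

By \eqref{eq:hol}, the holonomy of $Z_{i,s}$ is the translation by
$h=(a_i,b_i)$. Develop $Z_{i,s}$ into the cylinder $\RR^2/\ZZ h$. All
boundary edges lie in the first quadrant, so each boundary circle maps
homeomorphically onto an essential simple closed curve. The developing
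map is an orientation-preserving local isometry. The number of
preimages of a point is zero near the ends of the cylinder and changes
by one across each of the two curves. Hence the map is an isometry
onto the region between the curves.

Place the initial point of one seam at the origin. The boundary curve
through this point is the same for $s=-1$ and $s=0$. The other
boundary curve has the same sequence of edges at both times, starting
at $w_{i,-2D}$ and $w_{i,0}$, respectively. These points differ by
$h$. So we obtain an isometry $Z_{i,-1}\to Z_{i,0}$ that is a
translation in charts and the identity on the boundary. Extend these
isometries by the identity to $\phi:X'_{-1}\to X'_0$.

An inactive slit has the same vector at both times and contains no
singular point. Its initial point is not interior to any $Z_{i,s}$, so
$\phi$ fixes this point and has derivative $I$ there. Thus $\phi$
takes each inactive slit to itself. It also fixes the partners, which
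are edges not interior to the annuli. Therefore $\phi$ induces an
isometry $X_{-1}\to X_0$ preserving $\omega$. The map
\[
  \psi=\phi^{-1}\sigma:X\to X,\qquad X=X_{-1},
\]
is affine with derivative
$\operatorname{diag}(\eps\lambda,\pm1/\lambda)$. So it is
pseudo-Anosov, and $\psi^*\omega=\eps\lambda\omega$.

\subsection{The action on homology}

No arc of an inactive slit joins the two boundary circles of
$Z_{i,-1}$. Indeed, a slit can cross a ring from side to side only in
the middle row of its patch. The only inactive slits whose middle row
is active are those of the patches $\sigma^D\Pi_c$, and
Lemma~\ref{lem:fit} applies to them.

So $Z_{i,-1}$ has a core curve $\gamma_i$ that avoids the inactive
slits and crosses each seam once, at its midpoint. Orient $\gamma_i$
by the core axis and co-orient it by the rung axis. Write
$\langle\cdot,\gamma_i\rangle$ for the intersection number with this
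co-oriented curve. Let $T$ be the product of the Dehn twists about the
disjoint curves $\gamma_i$ that acts by
\[
  T_*v=v+\sum_i\langle v,\gamma_i\rangle\gamma_i.
\]

The twist $T$ adds $h$ to the holonomy of a seam, changing it from
$w_{i,-2D}$ to $w_{i,0}$. Hence $\phi T$ is isotopic, relative to the
inactive slits and the complement of the annuli, to a homeomorphism
$J$ that maps each seam affinely to the corresponding seam. Such a $J$
is induced by a homeomorphism $Y_{-1}\to Y_0$. As a map of $Y$, the
latter is isotopic to the identity. To see this, note that it is
supported in the enlarged active rings, it preserves a rung of
$R'_{i,0}$, and it takes the old slit of $\Pi_c$ to the new one, which
lies in the same patch.

Thus $\psi$ is isotopic to $T\psi_0$, where $\psi_0=J^{-1}\sigma$ is
induced by a homeomorphism of $Y$ isotopic to $\sigma$. This
homeomorphism preserves the finite graph $\Gamma_Y$ formed by the
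slits and their partners, and $\psi_0$ preserves the corresponding
graph $\Gamma_X\subset X$. We have $H_1(X,\Gamma_X)=H_1(Y,\Gamma_Y)$,
and $\sigma$ has finite order. The exact sequences of the two pairs
show that all eigenvalues of $\psi_0$ on $H_1(X,\RR)$ are roots of
unity.

The curve $\gamma_j$ is obtained by regluing cores of the active rings
of index $j$. So $\langle\psi_0^k\gamma_j,\gamma_i\rangle$ can be
computed in $Y$. It equals $\eps^k$ times the total intersection
number of the cores of the rings of index $j$ and subscript $k$ with
those of index $i$ and subscript $0$. The contribution of $Y_B$ is
$(B_k)_{ji}$ for $0<k<2D$, is zero for $k=0$, and has period $2D$. The
contribution of $Y_A$ is $(A_k)_{ji}$ for $0<k<D$, is zero for $k=0$,
and changes sign when $k$ increases by $D$. Therefore
\[
  \sum_{k\ge1}(\eps x)^k\langle\psi_0^k\gamma_j,\gamma_i\rangle
  =(I-M(x))_{ji}.
\]
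The identity $\det(I-UV)=\det(I-VU)$ now gives
\[
  \det(I-\eps xT_*\psi_{0*})=\det(I-\eps x\psi_{0*})\,\det M(x).
\]
This proves Proposition~\ref{prop:geometry}. \qed

\section{Admissible polynomials as determinants}\label{sec:algebra}

Fix an admissible polynomial $p$ with largest root $\lambda$.

\begin{proposition}\label{prop:algebra}
  There are $D$, $A$ and $B$ satisfying the hypotheses of
  Proposition~\ref{prop:geometry} such that $(\det M)/P$ is a quotient
  of cyclotomic products.
\end{proposition}

We first find a matrix that has the right determinant and is close to
one with the right signs. We then correct the signs by a term of rank
one that does not change the determinant.

We work with power series over $\ZZ[\theta]$, where $\theta^2=1$. Write
$f=f'+\theta f''$ and $f_\pm=f'\pm f''$; primes never denote
derivatives. Inequalities between series are meant coefficientwise.
Call $f$ \emph{large} if $f(0)=0$, $f',f''\ge0$, and the coefficients
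of both $f'$ and $f''$ tend to infinity. Let $\calA_r$ be the ring of
series with
\[
  \|f\|=\sum_k(|f'_k|+|f''_k|)r^k<\infty.
\]
Since $P\equiv P^\vee$ mod~2, there is a polynomial $\bP$ over
$\ZZ[\theta]$ with $\bP_+=P$ and $\bP_-=P^\vee$.

\begin{lemma}\label{lem:loops}
  There is an $r\in(1/\lambda,1)$ and a factorization
  \[
    \bP u=(1-f)\prod_{i=1}^{s}(1-\theta x^{k_i})
    \qquad(s\ge0,\ k_i\ge1)
  \]
  with the following properties. The series $u\in1+x\ZZ[[x]]$ is
  holomorphic and zero-free on a neighborhood of $|x|\le r$. The
  series $f$ lies in $\calA_r$, and $f-2g$ is large for some
  polynomial $g\in x\ZZ[x]$ with $g\ge0$ and $g(r)>1$.
\end{lemma}
\begin{proof}
  Choose $\sqrt\lambda<\kappa_0<\kappa<\lambda$ so that the other
  roots of $p$ satisfy $1/\kappa_0<|\mu|<\kappa_0$. For a large
  integer $n_0$, define $\chi$ by
  \[
    1-4\chi=\exp\Big(-\sum_{k>n_0}\frac{(\lambda x)^k}{k}\Big)
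    =(1-\lambda x)\exp\Big(\sum_{k\le n_0}\frac{(\lambda x)^k}{k}\Big).
  \]
  The derivative of $4\chi$ is
  $\lambda(\lambda x)^{n_0}\exp(\sum_{k\le n_0}(\lambda x)^k/k)$. So
  $\chi$ is entire, $\chi\ge0$, and $\chi_k=\lambda^k/(4k)$ for
  $n_0<k\le2n_0+1$. Put $\zeta=\chi/(1-\chi)$.

  Let $\bP_1=\bP/\prod_{k\le n_0}(1-\theta x^k)^{o_k}$. The
  denominator will be the product in the statement; this is where we
  use $o_k\ge0$. By \eqref{eq:ok} and Lemma~\ref{lem:exponents},
  \[
    \frac{(\bP_1)_+}{(\bP_1)_-}
    =\prod_{k>n_0}\Big(\frac{1-x^k}{1+x^k}\Big)^{o_k}
    =(1-4\chi)e^{\eta_1},\qquad
    \eta_1=\sum_{k>n_0}O(\kappa_0^k)x^k,
  \]
  uniformly in $n_0$. Choose the coefficients of a series
  $\eta_2\in x^{n_0+1}\RR[[x]]$ successively in $[0,1)$ so that
  $e^{\eta_2}/(1-\chi)$ has integral coefficients. Define $u$ and $f$
  by $u(\bP_1)_-=e^{\eta_2}/(1-\chi)$ and $1-f=u\bP_1$. Then
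  \[
    1-f=e^\eta\big(1-(1+2\theta)\zeta\big),\qquad
    \eta_+=\eta_1+\eta_2,\quad\eta_-=\eta_2.
  \]
  The norm of $\eta$ at radius $1/\kappa$ is bounded independently of
  $n_0$. So $\rho=e^\eta-1$ satisfies
  $|\rho'_k|+|\rho''_k|\le c\kappa^k$ with $c\ge3$ independent of
  $n_0$, and $\rho_k=0$ for $k\le n_0$.

  Every $k>n_0$ is a sum of at most $k/n_0$ integers from
  $(n_0,2n_0+1]$. Hence the $k$th coefficient of
  $\sum_{j\ge1}(\chi/10)^j$ is at least
  $\lambda^k(80n_0+40)^{-k/n_0}$. Fix $n_0$ so large that this exceeds
  $c\kappa^k$ for all $k>n_0$. The absolute values of the coefficients
  of both components of $f-(1+2\theta)\zeta$ are then bounded by the
  coefficients of
  \[
    (1+3\zeta)\sum_{j\ge1}\frac{\chi^j}{10^j}
    \le3\sum_{j\ge1}10^{-j}\frac{\chi^j}{1-\chi}\le\frac\zeta3.
  \]
  So $2\zeta/3\le f',f''\le3\zeta$. Also $\zeta_k\ge3\kappa^k$ for
  $k>n_0$, so $f$ is large.

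  Define $r>0$ by $\chi(r)=9/10$. Then $r>1/\lambda$ because
  $\chi(1/\lambda)=1/4$, and $r<1/\kappa$ because $\zeta(r)=9$ is
  finite. This gives $f\in\calA_r$ and the claim about $u$. Finally,
  $f'(r)\ge6$ and every nonzero $f'_k$ is at least 2. Hence
  $\sum\lfloor f'_k/2\rfloor r^k\ge2$, and we take for $g$ a long
  truncation of $\sum\lfloor f'_k/2\rfloor x^k$.
\end{proof}

We keep this notation and introduce a second variable $y$, which will
later become a high power of $x$. Let $\calR$ be the ring of fractions
$F/(1+y)^K$, where $F\in\ZZ[x^{\pm1}][y]$ has degree at most $K$ in
$y$. A star replaces $x$ and $y$ by their inverses and transposes
matrices. Suppose that $Q$ is a matrix over $\calR$ with
$Q\equiv Q^*$ mod~2, and that $Q(x,0)$ and $Q^*(x,0)$ are polynomial
in $x$. Then we define a matrix $[Q]$ over $\ZZ[\theta][x]$ by
\[
  [Q]_+=Q(x,0),\qquad[Q]_-=Q^*(x,0).
\]

\begin{lemma}\label{lem:matrix}
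  For $n=s+3$, there is an $n\times n$ matrix $E$ with large entries
  in $\calA_r$ and a column vector $v\in\calR^n$ with the following
  properties.
  \begin{enumerate}
  \item Each entry of $(1+y)^2v$ is a quadratic polynomial in $y$
    whose three coefficients are positive for $r\le x\le1/r$.
  \item For every $\delta>0$ there is a matrix $Q$ as above such that
    the entries of $I-E-[Q]$ have norm less than $\delta$,
    $v^*Q^{-1}v=0$, and
    \[
      \det Q=P(x)C(x)\,\frac{(1+x^{-e}y)(1-y)^2}{(1+y)^3}
    \]
    for a cyclotomic product $C$ and an integer $e$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  \emph{The matrix $E$.} Let
  $W=\operatorname{diag}(\theta x^{k_1},\ldots,\theta x^{k_s},0,0)$.
  Let $\beta$ be the row $(x^\ell,\ldots,x^\ell,g,g)$ of length $s+2$,
  and let $\one$ be a column of ones. Fix $\ell\ge1$ so big that
  $a=f-\beta(I-W)^{-1}\one$ is large. Put
  \[
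    G=\begin{pmatrix}1-a&-\beta\\-\one&I-W\end{pmatrix},\qquad
    E=\begin{pmatrix}a&a\beta\\a\one&W+(1+a)\one\beta\end{pmatrix}.
  \]
  All entries of $E$ are large, and
  \begin{equation}\label{eq:E}
    \begin{pmatrix}1&0\\\one&I\end{pmatrix}G
    \begin{pmatrix}1&\beta\\0&I\end{pmatrix}=I-E.
  \end{equation}
  Let $G_1$ be the Schur complement in $G$ of the lower right
  $2\times2$ identity block. Elementary operations over $\calA_r$ turn
  $G_1$ into
  $\operatorname{diag}(1-f,1-\theta x^{k_1},\ldots,1-\theta x^{k_s})$.
  For a unit $w$, the matrix $\operatorname{diag}(w,w^{-1})$ is a
  product of elementary matrices. So Lemma~\ref{lem:loops} gives
  \[
    G_1=U\operatorname{diag}(\bP u,1,\ldots,1)V,
  \]
  where $U$ and $V$ are products of elementary matrices over
  $\calA_r$.

  \emph{Approximating $G_1$.} Write $u=\prod(1-x^k)^{d_k}$ with
  $d_k\in\ZZ$. Since $\log u$ is holomorphic near $|x|\le r$, we have
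  $\sum|d_k|r^k<\infty$, and the product converges in norm. Truncate
  it, and replace each factor $(1-x^k)^{-1}$ by $(1-x^{jk})/(1-x^k)$
  with $j$ big. We get a cyclotomic product $C$ as close to $u$ as we
  like. After multiplying by one more factor $1-x^j$ if necessary,
  $PC$ is monic, say of degree $e$. Then $x^e(PC)^*=P^\vee C$. Put
  \[
    \Delta=\operatorname{diag}
    \Big(PC\,\frac{1+x^{-e}y}{1+y},1,\ldots,1\Big).
  \]
  The matrix $\Delta^*$ is given by the same formula with $P^\vee$ in
  place of $P$.

  In each elementary factor of $U$ and $V$, truncate the off-diagonal
  entry to a polynomial and divide it by $1+y$. This gives matrices
  $\hat U,\hat V$ over $\calR[\theta]$ of determinant 1. At $y=0$ they
  are close to $U$ and $V$, while $\hat U_\pm^*$ and $\hat V_\pm^*$
  equal $I$. Define
  \[
    Q_1=\hat U_+\hat V_-^*\,\Delta\,\hat V_+\hat U_-^*,
    \quad\text{so that}\quad
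    Q_1^*=\hat U_-\hat V_+^*\,\Delta^*\,\hat V_-\hat U_+^*.
  \]
  Then $Q_1\equiv Q_1^*$ mod~2, $\det Q_1=\det\Delta$, and $[Q_1]$ is
  as close to $G_1$ as we like.

  \emph{The matrix $Q$.} Let $\alpha=(\one+y\beta^*)/(1+y)$. At $y=0$
  we have $\alpha=\one$ and $\alpha^*=\beta$. Let $\alpha_0$ be
  $\alpha$ with its first $s$ entries replaced by zero. Put
  \begin{gather*}
    H=\frac1{(1+y)^2}\begin{pmatrix}1+y^2&2y\\2y&1+y^2\end{pmatrix},
    \qquad
    F=\begin{pmatrix}1&0\\\alpha&I\end{pmatrix}
    \begin{pmatrix}1&-\alpha_0^*\\0&I\end{pmatrix},\\
    Q=F(Q_1\oplus H)F^*.
  \end{gather*}
  We have $H^*=H$, $H(x,0)=I$ and $\det H=(1-y)^2/(1+y)^2$. By
  \eqref{eq:E} and the definition of $G_1$,
  $F(x,0)(G_1\oplus I)F^*(x,0)=I-E$. So $[Q]$ is close to $I-E$, and
  $\det Q$ is as claimed.

  \emph{The vector $v$.} Put $v=-F\,(0,\ldots,0,1,y)^T/(1+y)$. It does
  not depend on the approximations. Since $(y,1)H^{-1}(1,y)^T=0$, we
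  have $v^*Q^{-1}v=0$. Each entry of $(1+y)^2v$ is one of
  \begin{align*}
    &g+(1+g)y+y^2, && g+(1+gx^{-\ell})y+x^{-\ell}y^2,\\
    &(g-1)+gg^*y+g^*y^2, && g+gg^*y+(g^*-1)y^2.
  \end{align*}
  Both $g$ and $g^*$ exceed 1 on $[r,1/r]$, which gives (1).
\end{proof}

\begin{lemma}\label{lem:tent}
  Given finitely many Laurent polynomials $\pi$ that are positive on
  $[r,1/r]$, there is a constant $c_0>0$ with the following property.
  For every integer $b\ge0$ there is a $q\in\ZZ[x]$ with $x^bq^*=q$
  such that
  \[
    (q\pi)_k\ge r^{-\min(k,\,b-k)}-c_0
    \quad\text{for all $k\in\ZZ$ and all the given $\pi$.}
  \]
\end{lemma}
\begin{proof}
  Let $\Phi(k)=c\,(r^{k/j}+r^{(b-k)/j})^{-j}$. The first and second
  derivatives of $\log\Phi$ are bounded in absolute value by
  $|\log r|$ and $(\log r)^2/j$. Hence
  \[
    \sum_i\pi_i\Phi(k-i)=\Phi(k)\big(\pi(\xi_k)+O(1/j)\big)
  \]
  for some $\xi_k\in[r,1/r]$, uniformly in $b$ and $k$. Also
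  $\Phi(k)\ge c2^{-j}r^{-\min(k,b-k)}$. Choose $j$ and then $c$,
  independently of $b$, so that the sum is at least
  $r^{-\min(k,b-k)}$. Put $q=\sum_{k=0}^b\lfloor\Phi(k)\rfloor x^k$.
  Since $\Phi\le c$ outside $[0,b]$, we have $|q_k-\Phi(k)|\le c+1$
  for all $k\in\ZZ$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
  Take $E$ and $v$ from Lemma~\ref{lem:matrix}. Each entry of
  $(1+y)^4vv^*$ has the form $\sum_{l=0}^4\pi^{(l)}(x)y^l$, with all
  $\pi^{(l)}$ positive on $[r,1/r]$. Let $c_0$ be the constant of
  Lemma~\ref{lem:tent} for these Laurent polynomials, and let $d$
  bound the absolute values of the powers of $x$ in them. Choose
  $k_0>d$ so that all entries of $E'_k$ and $E''_k$ are at least
  $5c_0$ for $k\ge k_0-d$. Take $Q$ from Lemma~\ref{lem:matrix} with
  $\delta=r^{k_0}$. Let $K$ be a positive multiple of 12 such that
  $(1+y)^{K-1}Q$ is polynomial in $y$.

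  Now let $L$ be large, and put $y=x^L$ and $D=KL$. Take $q$ from
  Lemma~\ref{lem:tent} with $b=D-4L-2k_0$, and define
  \begin{align*}
    R&=x^{k_0}q\,(1+y)^4vv^*,\\
    A&=R+(1+x^D)I-(1+y)^K\,\frac{Q+Q^*}2,\\
    B^\circ&=R-(1+y)^{K-1}(1-y)\,\frac{Q-Q^*}2.
  \end{align*}
  These are integral Laurent polynomial matrices, each invariant under
  $Z\mapsto x^DZ^*$. We claim that $A$ and $B^\circ$ are nonnegative.
  By symmetry it suffices to consider the coefficients of $x^k$ for
  $k\le D/2$.

  The coefficients of $A-R$ and $B^\circ-R$ are bounded independently
  of $L$. For $k\le L/2$ they are those of $I-[Q]'$ and $-[Q]''$, so
  they differ from $E'_k$ and $E''_k$ by less than $r^{k_0-k}$. By
  Lemma~\ref{lem:tent}, the entries of $R_k$ are at least
  $r^{k_0-\min(k,\,D-4L-k)}-5c_0$. There are three ranges.
  \begin{itemize}
  \item If $k<k_0-d$, then $R_k=0$, and the differences above are
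    integers of absolute value less than 1. So $A_k=E'_k$ and
    $B^\circ_k=E''_k$. These are nonnegative, and zero for $k\le0$.
  \item If $k_0-d\le k\le L/2$, every entry of $A_k$ and $B^\circ_k$
    is at least $(5c_0-r^{k_0-k})+(r^{k_0-k}-5c_0)=0$.
  \item If $L/2<k\le D/2$, then $D-4L-k\ge2L$, so every entry is at
    least $r^{k_0-L/2}-O(1)$. This exceeds $30nD$ for large $L$. This
    range includes $m$ and $m+1$.
  \end{itemize}

  Put $B=(1+y)(1+y+\cdots+y^{K-1})B^\circ$. Then $B\ge B^\circ$ and
  $x^{2D}B^*=B$, so $A$ and $B$ have the required form. Moreover,
  \[
    (1+x^D)M=(1+x^D)I-A-\frac{1+y}{1-y}B^\circ
    =(1+y)^KQ-\frac{2R}{1-y}.
  \]
  The matrix $R$ is a scalar multiple of $vv^*$, and $v^*Q^{-1}v=0$.
  Hence
  \[
    \det M=\Big(\frac{(1+y)^K}{1+x^D}\Big)^n\det Q.
  \]
  For $L>e$, this is $P$ times a quotient of cyclotomic products. Its
  smallest zero in $(0,1)$ is therefore $1/\lambda$, and
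  $\lambda^m\ge10$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polynomials}]
  Admissibility is necessary by Proposition~\ref{prop:necessary}.
  Conversely, let $p$ be admissible.
  Propositions~\ref{prop:algebra} and~\ref{prop:geometry} give a
  pseudo-Anosov map $\psi$ of a closed connected surface $X$ with
  $\psi^*\omega=\eps\lambda\omega$. The characteristic polynomial of
  $\eps\psi^*$ agrees with $p$ up to cyclotomic factors. Since $p$ has
  no such factors, that polynomial is $p$ times a cyclotomic product.

  If $X$ were orientable, $\psi^*$ would preserve the cup product up
  to sign, and so it would have an eigenvalue of modulus $1/\lambda$.
  It has none, because $p$ is admissible. Hence $X$ is nonorientable.
\end{proof}

\end{document}
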